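\documentclass[12pt,letterpaper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\def\AAA{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\Fbar{\overline{\FF}_q}
\def\calB{\mathcal{B}}
\def\calY{\mathcal{Y}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{theorem}

\title{The number of points on a random linear section\\ of a Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over any fixed finite field $\FF_q$, we find the limiting probability that a complete intersection of given dimension in a growing Grassmannian is smooth. The degrees of the equations need not grow, and may all equal $1$. We show that the numbers of closed points of each degree on a smooth such intersection become independent Poisson variables. For curves, the number of rational points has mean $q+1+1/(q-1)$. This is exactly the law that Achter, Erman, Kedlaya, Wood, and Zureick-Brown conjectured for a random curve of large genus.
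\end{abstract}

\section{Introduction and results}

The usual way to obtain a Bertini theorem over a finite field is to fix a variety and cut it by hypersurfaces of large degree. Poonen \cite{poonen} found the probability that one such hypersurface cuts out a smooth subscheme, and Bucur and Kedlaya \cite{bk} treated several hypersurfaces.

To state their result, let $X$ be a smooth projective variety of dimension $m$ over a finite field $\FF_q$ of characteristic $p$, with a given projective embedding. Given degrees $d_1\le\dots\le d_k$, choose homogeneous polynomials $f_1,\dots,f_k$ of these degrees uniformly and independently, and let $V$ be their scheme of common zeros on $X$. We call $V$ \emph{smooth} if it is smooth of dimension $m-k$, and \emph{singular} at those of its points where this fails. Put
\[
L(Q,m,k)=\prod_{j=m-k+1}^{m}(1-Q^{-j}).
\]

\begin{theorem}[Bucur--Kedlaya]\label{T:bk}
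Fix $X$ and $k\le m$, and let the degrees tend to infinity in such a way that $d_k^mq^{-d_1/\max\{m+1,p\}}\to0$. Then the probability that $V$ is smooth tends to
\[
\prod_{x}\left(1-q^{-k\deg x}+q^{-k\deg x}L(q^{\deg x},m,k)\right),
\]
where $x$ runs over the closed points of $X$.
\end{theorem}

Their aim was to count points on random curves, and they found that complete intersection curves in $\PP^m$, for $m\ge3$, have fewer than $q+1$ rational points on average. If the degrees and then $m$ tend to infinity, the average tends to $(q+1)\prod_{j\ge3}(1-q^{-j})$. For the family of all curves, the stable cohomology of the moduli space \cite{mw} suggests a different answer \cite[Conjecture~1]{aekwz}.

\begin{conj}[Achter, Erman, Kedlaya, Wood, Zureick-Brown]\label{C:aekwz}
Fix $q$. As $g\to\infty$, the number of rational points on a random smooth curve of genus $g$ over $\FF_q$ converges, in distribution and in all moments, to a Poisson variable of mean
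\[
\lambda(q)=q+1+\frac1{q-1}.
\]
\end{conj}

It is shown in \cite{aekwz} that the predicted moments are correct when $q$ exceeds a large power of $g$. For fixed $q$, we know of no family of curves in the literature that has been shown to follow this law. In this paper we show that the linear sections of large Grassmannians follow it. Such curves are familiar in low genus: a general curve of genus $8$ is a linear section of $\Gr(2,6)$ \cite{mukai}.

The following heuristic explains the choice of Grassmannians. Let $X=\Gr(a,a+b)$ be the variety of $a$-dimensional subspaces of an $(a+b)$-dimensional space, in its Pl\"ucker embedding, so that $m=ab$. Take $k=m-\delta$, and write
\[
\pi_\delta(Q)=\prod_{j=1}^{\delta}(1-Q^{-j}),\qquad \lambda_\delta(Q)=\frac{Q^\delta}{\pi_\delta(Q)}.
\]
A given rational point of $X$ is a smooth point of $V$ with probability $q^{-k}L(q,m,k)$, and $L(q,m,k)\to\pi_\infty(q)/\pi_\delta(q)$ as $m\to\infty$. When $a$ and $b$ are both large, $\#X(\FF_q)$ is asymptotic to $q^m/\pi_\infty(q)$. The two infinite products cancel, and we expect $\lambda_\delta(q)$ smooth rational points. For $\delta=1$ this number is $\lambda(q)$.

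Our main theorem says that this reasoning gives the right answer, even when the degrees stay bounded. Let $p_\delta(n)$ be the number of partitions of $n$ having some part greater than $\delta$.

\begin{theorem}\label{T:main}
Fix a finite field $\FF_q$ and an integer $\delta\ge0$. Let $X=\Gr(a,a+b)$ with $a\le b\le a^2$, put $m=ab$ and $k=m-\delta$, and let $V\subset X$ be a random intersection of hypersurfaces of degrees $1\le d_1\le\dots\le d_k$, where
\begin{equation}\label{eq:degrees}
\log d_k\le (m+d_1)^{1/100}.
\end{equation}
The following hold as $a\to\infty$, uniformly in $b$ and in the degrees.
\begin{enumerate}
\item[(a)] The probability that $V$ is smooth tends to
\[
\prod_{j\ge1}(1-q^{-j})^{p_\delta(j+\delta)}>0.
\]
\item[(b)] Conditionally on $V$ being smooth, the numbers of closed points of $V$ of degrees $e=1,2,\dots$ converge, in distribution and in all joint moments, to independent Poisson variables of means $\lambda_\delta(q^e)/e$.
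\end{enumerate}
\end{theorem}

For $a$ large, condition \eqref{eq:degrees} holds whenever the degrees are all equal. Taking them equal to $1$, we obtain a Bertini theorem for linear sections over a fixed finite field, and the promised family of curves.

\begin{cor}\label{C:curves}
Fix $q$. As $a\to\infty$, the proportion of $\FF_q$-linear subspaces of codimension $a^2-1$ in Pl\"ucker space that meet $\Gr(a,2a)$ in a smooth curve tends to
\[
\prod_{j\ge1}(1-q^{-j})^{p(j+1)-1},
\]
where $p(\cdot)$ is the partition function. These curves are geometrically connected, and their genus tends to infinity. The number of rational points on a random one converges, in distribution and in all moments, to a Poisson variable of mean $q+1+1/(q-1)$.
\end{cor}

Over $\FF_2$, for instance, about $3.9\%$ of the sections are smooth in the limit. The smooth ones have $4$ rational points on average, and a proportion $e^{-4}$ of them have none. We do not prove Conjecture~\ref{C:aekwz} itself, as these curves form only a small part of the moduli space.

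If the degrees grow fast enough with $a$, then Theorem~\ref{T:main} follows from \cite{bk} and the computation above. For bounded degrees, the method of \cite{poonen,bk} does not apply. It controls points of high degree by adding $p$-th powers to the equations, and there is no room to do this with linear forms. Moreover, B\'ezout's theorem now loses a factor that is more than exponential in $m$.

We still sieve over closed points, but sort them by the dimension of their linear span. In place of $p$-th powers, we use the fact that the Frobenius conjugates of a singular point are singular. Imposing $T$ consecutive conjugates, and eliminating the point by Cramer's rule, saves a factor $q^{T}$. (Determinants formed from a point and its Frobenius conjugates go back to Moore, and underlie the method of St\"ohr and Voloch \cite{sv}.) For $T$ somewhat larger than $m$, this saving outweighs the loss. The remaining work is to show that $V$ almost surely avoids the points whose conjugates impose dependent conditions. There we use the analogue for field extensions of Kneser's addition theorem, due to Hou, Leung, and Xiang \cite{hlx}.

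Point counts over a fixed field are known for many other families, including hyperelliptic curves \cite{kr}, plane curves \cite{bdfl}, trigonal curves \cite{wood}, and curves on Hirzebruch surfaces \cite{ew}. In each of these the curves map to a fixed variety, and the limit is a finite sum of bounded random variables. The idea of letting the ambient variety grow appears in work of Kurlberg and Wigman \cite{kw}. In their families the mean tends to infinity and the normalized limit is Gaussian.

\section{Proofs}

Throughout, $q$ and $\delta$ are fixed, $a$ is large, and all limits are taken as $a\to\infty$. Put $n=a+b$, and let $M=\binom na$ be the number of Pl\"ucker coordinates. Our hypotheses give
\[
n\le 2m^{2/3},\qquad b\ge m^{1/2},\qquad \log M=O(m^{1/2}\log m).
\]
We write $\sigma$ for the $q$-power Frobenius. By a \emph{Pl\"ucker form} we mean a linear form in the Pl\"ucker coordinates. The \emph{jet} of a form at a point is its restriction to the first-order neighborhood of that point in $X$.

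If Pl\"ucker forms over $\Fbar$ can take arbitrary values, or arbitrary jets, on a finite set of points, then so can forms of any positive degree: multiply by a form that vanishes nowhere on the set.

We begin with the points of low degree. The \emph{distance} between $x,x'\in X(\Fbar)$ is $a-\dim(x\cap x')$. Let $Z\subset X$ be a reduced finite subscheme of degree $E$. Join two geometric points of $Z$ when their distance is less than $2E$, and call the connected components of the resulting graph \emph{clusters}.

\begin{lemma}\label{L:clusters}
Fix $E$.
\begin{enumerate}
\item[(a)] If $Z$ has $E$ clusters, then Pl\"ucker forms take arbitrary jets on $Z$.
\item[(b)] If $Z$ has $c<E$ clusters, then $Z\subset V$ with probability at most $q^{-k(c+1)}$.
\item[(c)] The number of $Z$ with $c$ clusters is at most $q^{mc+O_E(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $x$ is at distance at least $2E$ from each of $x_1,\dots,x_l$, where $l<E$. We claim that the Pl\"ucker forms with zero jet at every $x_i$ take arbitrary jets at $x$.

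Let $0\ne v\in x$. The linear forms on $\Fbar^n$ that vanish on $x_i$ and on $v$ restrict to a space of dimension at least $2E-1$ on $x$. We may therefore pick two of them for each $i$, so that all $2l$ are independent on $x$. Extend them to forms $\xi_1,\dots,\xi_{a-1}$ whose common kernel on $x$ is spanned by $v$. For any linear form $\eta$, the Pl\"ucker form $\xi_1\wedge\dots\wedge\xi_{a-1}\wedge\eta$ has zero jet at each $x_i$. It is nonzero at $x$ if $\eta(v)\neq0$. If $\eta$ vanishes on $x$, then it vanishes at $x$, and its differential on the tangent space $\Hom(x,\Fbar^n/x)$ is a nonzero multiple of $\phi\mapsto\eta(\phi(v))$. Varying $v$ and $\eta$ proves the claim, and hence (a).

For (b), take two points from one cluster and one point from each of the others. The first two impose independent conditions on Pl\"ucker forms, and by the claim each further point imposes a new condition.

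For (c), consider a Frobenius orbit of $g$ clusters and choose one cluster in it. The intersection $A$ and the sum $A'$ of the subspaces in this cluster are defined over $\FF_{q^g}$, and their dimensions are within $2E^2$ of $a$. There are at most $q^{gm+O_E(n)}$ such pairs $A\subset A'$. Each pair allows only boundedly many clusters, because all points of $Z$ are defined over $\FF_{q^{E!}}$. Multiplying over the orbits gives (c).
\end{proof}

Let $N_e$ and $N'_e$ be the numbers of smooth and of singular closed points of $V$ of degree $e$. Put
\[
\mu_e=\frac{q^{\delta e}}{e}\left(\frac1{\pi_\infty(q^e)}-\frac1{\pi_\delta(q^e)}\right).
\]

\begin{cor}\label{C:low}
For fixed $r$, the variables $N_e,N'_e$ with $e\le r$ converge, in distribution and in all joint moments, to independent Poisson variables of means $\lambda_\delta(q^e)/e$ and $\mu_e$ respectively.
\end{cor}

\begin{proof}
Since
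\[
\#X(\FF_Q)=Q^m\prod_{j=1}^a\frac{1-Q^{-b-j}}{1-Q^{-j}},
\]
the number of closed points of $X$ of degree $e$ is asymptotic to $q^{me}/(e\,\pi_\infty(q^e))$. Each is a smooth point of $V$ with probability $q^{-ke}L(q^e,m,k)$, and a singular point with probability $q^{-ke}(1-L(q^e,m,k))$, provided that Pl\"ucker forms take arbitrary jets there.

A joint factorial moment is a sum, over tuples of distinct closed points of prescribed degrees, of the probability that they are points of $V$ of prescribed kinds. Let $Z$ be the union of such a tuple, and let $E$ be its degree. By Lemma~\ref{L:clusters}(b) and (c), the tuples with fewer than $E$ clusters contribute at most $q^{-m+O_E(n)}=o(1)$, and they form a vanishing proportion of all tuples. For every other tuple, Lemma~\ref{L:clusters}(a) shows that the probability is the product of the local probabilities above. The factorial moments therefore converge to those of the stated Poisson variables, and the method of moments \cite[\S30]{billingsley} gives convergence in distribution.
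\end{proof}

It remains to show that singular points of large degree are rare. In what follows, a \emph{variety} is an integral closed subscheme of an affine space over $\FF_q$, and its degree is that of its projective closure. We use B\'ezout's theorem in this form: if a polynomial of degree at most $D$ does not vanish on a variety $Y$, then it cuts out components of dimension $\dim Y-1$ whose degrees sum to at most $D\deg Y$.

\begin{lemma}\label{L:frobenius}
Let $U$ be a finite-dimensional $\FF_q$-vector space, and let $s,\Delta,T$ be positive integers. Let $\phi_1,\dots,\phi_s$ be linear maps from $U$ to the space of polynomials over $\FF_q$ of degree at most $\Delta$ on $\AAA^N$. Let $\Sigma$ be the set of $y\in\AAA^N(\Fbar)$ for which the $sT$ linear forms
\[
w\mapsto\phi_\alpha(w)(\sigma^iy)\qquad(1\le\alpha\le s,\ 0\le i<T)
\]
on $U\otimes\Fbar$ are independent. Then for any variety $Y\subset\AAA^N$, the proportion of $w\in U$ for which $\phi_1(w),\dots,\phi_s(w)$ have a common zero in $Y\cap\Sigma$ is at most
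\[
2\deg(Y)\,(2s\Delta q^T)^{\dim Y}q^{-sT}.
\]
\end{lemma}

\begin{proof}
Put $D=2s\Delta q^{T-1}$. We first claim that if $P_1,\dots,P_l,P_0$ are polynomials over $\FF_q$ of degree at most $D$, then $(P_1/P_0,\dots,P_l/P_0)$ takes at most $\deg(Y)(qD)^{\dim Y}$ values in $\FF_q^l$ on the points of $Y(\Fbar)$ where $P_0\neq0$. Indeed, if each $P_i$ agrees on $Y$ with an $\FF_q$-multiple of $P_0$, there is at most one value. Otherwise, for some $i$ the polynomial $\prod_{c\in\FF_q}(P_i-cP_0)$ does not vanish on $Y$. It has degree at most $qD$ and vanishes wherever the value is rational, so the claim follows by B\'ezout's theorem and induction on $\dim Y$.

Now form the matrix of polynomials $\phi_\alpha(w)^{q^i}$, with rows indexed by $(\alpha,i)$ and columns indexed by the elements $w$ of a basis of $U$. Its minors of size $sT$ have degree at most $s\Delta(1+q+\dots+q^{T-1})\le D$. We may assume that $Y$ meets $\Sigma$, so that one of these minors, say $P_0$, does not vanish on $Y$. Write $w=(w',w'')$, where $w'\in\FF_q^{sT}$ consists of the coordinates corresponding to the columns of $P_0$.

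If $y$ is a common zero of the $\phi_\alpha(w)$, then so is each $\sigma^iy$, and hence $w$ lies in the kernel of the matrix at $y$. If $P_0(y)\ne0$, Cramer's rule writes the coordinates of $w'$ as $P_i(y)/P_0(y)$, where the $P_i$ have degree at most $D$ and depend only on $w''$. By the claim, the proportion of $w$ with such a zero $y\in Y$ is at most $\deg(Y)(qD)^{\dim Y}q^{-sT}$. By B\'ezout's theorem and induction, the zeros with $P_0(y)=0$ contribute at most $2/q$ times this amount.
\end{proof}

The \emph{rank} of a closed point $x\in X$ is the number of independent linear conditions that it imposes on Pl\"ucker forms over $\FF_q$. A geometric point $x$ is \emph{$T$-free} if $x,\sigma x,\dots,\sigma^{T-1}x$ are distinct and Pl\"ucker forms over $\Fbar$ take arbitrary jets on these points. This depends only on the underlying closed point. A closed point of degree $e$ is \emph{free} if it is $e$-free.

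The Grassmannian is covered by $M$ standard charts. We fix one, and identify it with the space $\AAA^m$ of $a\times b$ matrices $t=(t_{rc})$. The Pl\"ucker forms become the span $W$ of the minors of $t$ of all sizes, including the empty minor $1$. The rank of $x$ is the dimension of the image $W(x)$ of $W$ in the residue field of $x$. The $f_i$ become polynomials of degree at most $\Delta=ad_k$.

\begin{cor}\label{C:frobenius}
Let $h$ and $T$ be positive integers.
\begin{enumerate}
\item[(a)] For a variety $Y\subset\AAA^m$, the probability that $V$ contains a closed point of $Y$ of rank at least $h$ is at most $2\deg(Y)(2m\Delta q^h)^{\dim Y}q^{-kh}$.
\item[(b)] The probability that $V$ is singular at a $T$-free point of $\AAA^m$ is at most $2m(4m\Delta)^{2m}q^{-T}$.
\end{enumerate}
\end{cor}

\begin{proof}
We apply Lemma~\ref{L:frobenius} to the space of all tuples $(f_1,\dots,f_k)$. For (a), use the $k$ polynomials $f_i$, with $h$ in place of $T$. If $w_1(x),\dots,w_h(x)$ are independent over $\FF_q$, then the Moore determinant $\det(w_j(x)^{q^i})_{0\le i<h,\,1\le j\le h}$ is nonzero. Thus the points of rank at least $h$ belong to $\Sigma$.

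For (b), at a singular point there is a relation $\sum u_i\,df_i=0$ with some $u_{i_0}=1$. Fix $i_0$, and regard the other $u_i$ as additional variables. On $\AAA^{m+k-1}$, use the $s=m+k$ polynomials $f_i$ and $\sum_iu_i\,\partial f_i/\partial t_{rc}$. At any point $(x,u)$, their values are independent linear forms in the jets of the $f_i$ at $x$. Hence $(x,u)\in\Sigma$ whenever $x$ is $T$-free. Take $Y=\AAA^{s-1}$ and sum over $i_0$.
\end{proof}

To use this, we need to know that free points are plentiful. Freeness can be certified by a bounded number of rows. A \emph{strip} of a matrix is a submatrix formed by $12$ of its rows. A $12\times\gamma$ matrix $z$ over $\Fbar$ is \emph{$T$-spanning} if the map
\[
\textstyle\bigwedge^4\Fbar^{\gamma}\longrightarrow\bigoplus_{i=0}^{T-1}\bigwedge^4\Fbar^{12}
\]
induced by $z,\sigma z,\dots,\sigma^{T-1}z$ is surjective. This property persists when columns are added.

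\begin{lemma}\label{L:strip}
A matrix $x$, of any size, that has a $T$-spanning strip is $T$-free.
\end{lemma}

\begin{proof}
We keep the notation $a\times b$ for the size of $x$. Let $I$ be the set of rows of the strip, and let $e_1,\dots,e_a$ be the standard basis of $\Fbar^a$. View $P(t)=(1\mid t)$ as a map $\Fbar^a\oplus\Fbar^b\to\Fbar^a$. For a set $J$ of rows and $\omega\in\bigwedge^{\#J}(\Fbar^a\oplus\Fbar^b)$, let $[J,\omega]$ be the coefficient of $e_J=\bigwedge_{r\in J}e_r$ in $P(t)\omega$. This is a linear combination of minors of $t$.

The $T$ conjugates of $x$ are distinct, by surjectivity. Let $x'$ be one of them. For each $4$-element set $J\subset I$, choose $\omega_J\in\bigwedge^4\Fbar^b$ whose image under the strip is $e_J$ at $x'$ and $0$ at the other conjugates. For each column $c$, let $\xi_c$ be the vector such that $P(t)\xi_c$ is column $c$ of $t-x'$.

For $r\in I$, write $I=\{r\}\sqcup J_1\sqcup J_2\sqcup K$ with $\#J_1=\#J_2=4$. For any vector $v$, the function
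\[
[I,\ \omega_{J_1}\wedge\omega_{J_2}\wedge e_K\wedge v]
\]
has zero jet at the other conjugates. For $v=e_r$, its value at $x'$ is $\pm1$. For $v=\xi_c$, it vanishes at $x'$ and has differential $\pm dt_{rc}$ there.

For $r\notin I$, write $I=J_1\sqcup J_2\sqcup J_3$ with each $\#J_l=4$, and consider
\[
[I\cup\{r\},\ \omega_{J_1}\wedge\omega_{J_2}\wedge\omega_{J_3}\wedge\xi_c].
\]
At any other conjugate, the projection of each $P(t)\omega_{J_l}$ to the rows $I\cup\{r\}$ is divisible by $e_r$. Any two of these projections have zero product, so the function has zero jet there. At $x'$ it vanishes, and its differential is $\pm dt_{rc}$ plus a combination of the $dt_{ic}$ with $i\in I$. The functions we have constructed thus give all jets at $x'$.
\end{proof}

From now on we put
\[
T=\lfloor m^{6/5}\rfloor,\qquad H=\lfloor m^{13/10}\rfloor.
\]

\begin{lemma}\label{L:random}
Let $e\le H$ and $\gamma\ge m^{1/2}/3$. A uniformly random $12\times\gamma$ matrix over $K=\FF_{q^e}$ fails to be $e$-spanning with probability at most $q^{-e\gamma/40}$.
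\end{lemma}

\begin{proof}
The matrix is $e$-spanning if and only if the induced $\FF_q$-linear map $\bigwedge^4\FF_q^\gamma\to\bigwedge^4K^{12}$ is surjective. If this fails, there is a nonzero alternating $K$-multilinear $4$-form $\phi$ on $K^{12}$ such that $\Tr_{K/\FF_q}\phi$ vanishes on every quadruple of columns. There are fewer than $q^{495e}$ forms $\phi$, and we fix one.

Take four disjoint groups of $g=\lfloor\gamma/4\rfloor$ columns, and put $s_i=\min\{\lceil e/8\rceil,\lceil g/2\rceil^i\}$. Then $s_0=1$, and $s_3=\lceil e/8\rceil$ because $g^3\gg m^{3/2}$. Starting from $\Phi_0=\FF_q\phi$, we try to construct $\FF_q$-spaces $\Phi_i$ of $(4-i)$-forms for $i=1,2,3$. We require that $\dim\Phi_i=s_i$, and that $\Phi_i$ lie in the $\FF_q$-span of the contractions of $\Phi_{i-1}$ by the columns of group $i$.

Reveal these columns one at a time, and let $\Psi$ be the span of the contractions obtained so far. We are done if $\dim\Psi\ge e/8$, so suppose not. Call the next column a failure if it contracts some nonzero $\psi\in\Phi_{i-1}$ into $\Psi$. The contraction of a fixed $\psi\neq0$ is a nonzero $K$-linear function of the column, so it lies in $\Psi$ with probability at most $q^{\dim\Psi-e}\le q^{-7e/8}$. The number of lines in $\Phi_{i-1}$ is at most $q^{2(s_{i-1}-1)}\le q^{e/4}$. A failure therefore has conditional probability at most $q^{-5e/8}$, and every other column increases $\dim\Psi$ by $s_{i-1}$.

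If $e\le8$, the construction of $\Phi_i$ breaks down only if all $g$ columns fail. If $e\ge9$, it breaks down only if at least half of them fail, which has probability at most $2^gq^{-5eg/16}$. In both cases the probability is at most $q^{-eg/5}$.

Given $\Phi_3$, each column of the fourth group must satisfy the $s_3$ independent conditions $\Tr\psi=0$, $\psi\in\Phi_3$. This has probability at most $q^{-eg/8}$. The total is at most $4q^{495e-eg/8}\le q^{-e\gamma/40}$.
\end{proof}

This suffices to deal with the points of high rank.

\begin{cor}\label{C:high}
If $\log d_k\le m^{1/10}$, then the probability that $V$ is singular at a closed point of rank at least $H$ tends to $0$.
\end{cor}

\begin{proof}
We have $M(4m\Delta)^{2m}=\exp O(m^{11/10})$. Hence Corollary~\ref{C:frobenius}(b), summed over the charts, takes care of the $T$-free points.

A strip of $t$ is $T$-spanning exactly when a certain matrix with $495T$ rows has maximal rank. Its entries are the $q^i$-th powers of the $4\times4$ minors of the strip, for $0\le i<T$, so its maximal minors have degree at most $1980q^T$. By Lemma~\ref{L:random} with $e=T$, one of these maximal minors is a nonzero polynomial.

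Applying this to $\delta+1$ disjoint strips gives $\delta+1$ nonzero polynomials in disjoint sets of variables. By Lemma~\ref{L:strip}, they all vanish at every point of the chart that is not $T$-free. Such points are therefore covered by varieties of dimension $m-\delta-1=k-1$ and of total degree at most $(1980q^T)^{\delta+1}$. By Corollary~\ref{C:frobenius}(a), the probability that $V$ contains such a point of rank at least $H$, in any chart, is at most
\[
2M(1980q^T)^{\delta+1}(2m\Delta)^mq^{-H}=o(1).\qedhere
\]
\end{proof}

We turn to the points of rank at most $H$. Those that are not free can have arbitrarily large degree, as the points of a line in $X$ show. We will cover them by varieties, and count these using the following consequence of Kneser's theorem. All dimensions are over $\FF_q$, and a product of subspaces means the span of the products of their elements.

\begin{lemma}\label{L:kneser}
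Let $S\subset R$ be finite-dimensional subspaces of a field $\Omega\supset\FF_q$, with $1\in S$. Suppose that $S$ lies in no subfield of degree at most $\dim R$ over $\FF_q$. Then the space $A=\{u\in\Omega:uS\subset R\}$ has dimension at most $\dim R-\frac12\dim S$.
\end{lemma}

\begin{proof}
We may assume $A\neq0$. The theorem of Hou, Leung, and Xiang \cite{hlx} (see also \cite[Theorem~2]{bsz}) states that nonzero finite-dimensional subspaces $A',S'$ of $\Omega$ satisfy
\[
\dim A'S'\ge\dim A'+\dim S'-\dim F,\qquad\text{where } F=\{u\in\Omega:uA'S'\subset A'S'\}.
\]
Let $F$ be the stabilizer of $AS$, which is a field of degree at most $\dim R$. Apply the theorem to $A'=AF$ and $S'=SF$, whose product is $AS\subset R$. By hypothesis, $SF$ is an $F$-space strictly containing $F$. Thus $\dim SF-\dim F\ge\frac12\dim SF\ge\frac12\dim S$.
\end{proof}

\begin{lemma}\label{L:cover}
For $1\le h\le H$, the closed points of $\AAA^m$ that have rank $h$ and are not free can be covered by a collection $\calY$ of varieties of dimension less than $h$, with
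\[
\sum_{Y\in\calY}\deg(Y)\,q^{h\dim Y}\le q^{\,mh-m\min\{h,m\}/2500}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the upper left $\lfloor a/2\rfloor\times\lfloor b/2\rfloor$ block of $t$. It has $\beta=(\frac14+o(1))m$ entries. List the entries of $t$ as $t_1,\dots,t_m$, first those of $B$ row by row, and then the others row by row. Let $W_\nu$ be the span of $1$ and of the minors whose lower right corner is among $t_1,\dots,t_\nu$. Its elements involve only these variables, and $W_\beta$ is the span of the minors of $B$.

Let $x$ be a closed point of rank $h$ that is not free. Put $h_\nu=\dim W_\nu(x)$, and let $K$ be the field generated by the entries of $x$ in $B$. We distinguish three cases:
\begin{enumerate}
\item[(i)] $h_\beta\le h/2$;
\item[(ii)] $h_\beta>h/2$ and $[K:\FF_q]\le h$;
\item[(iii)] $h_\beta>h/2$ and $[K:\FF_q]>h$.
\end{enumerate}

\emph{Construction of the varieties.} We construct varieties $Y_\nu\subset\AAA^\nu$, containing the projection of $x$, such that every element of $W_\nu$ that vanishes at $x$ vanishes on $Y_\nu$. In cases (i) and (iii), we start at $\nu_0=0$ with $Y_0=\AAA^0$. In case (ii), we start at $\nu_0=\beta$, and take $Y_\beta$ to be the projection of $x$.

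At step $\nu>\nu_0$, begin with $Y_{\nu-1}\times\AAA^1$. As long as some element of $W_\nu$ vanishes at $x$ but not on the current variety, \emph{cut} by such an element and pass to a component containing the projection of $x$. Let $n_\nu$ be the number of cuts made, so that
\[
\dim Y_\nu=\dim Y_{\nu-1}+1-n_\nu.
\]

We choose the cuts as follows. Fix a set $\calB$ of $h$ minors such that $\calB\cap W_\nu$ gives a basis of $W_\nu(x)$ for every $\nu$. Call step $\nu$ \emph{linear} if $t_\nu(x)$ is an $\FF_q$-linear combination of $1,t_1(x),\dots,t_{\nu-1}(x)$. At a linear step, the first cut is by such a linear relation. Every other cut is by a relation that expresses one minor in terms of $\calB\cap W_\nu$, and we take this minor to be $t_\nu$ when possible. These choices can be made, because relations of the latter kind span all the relations in $W_\nu$.

Let $\calY$ be the collection of all the resulting varieties $Y_m$.

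\emph{Most steps have exactly one cut.} Fewer than $h$ steps are nonlinear. Let $z$ be the number of steps with $n_\nu=0$. These steps are nonlinear, so $\dim Y_m\le z<h$. Since $\dim Y_m\geq0$, we also have $\sum_\nu\max\{n_\nu-1,0\}\le z$. In particular, there are fewer than $2h$ cuts other than the first cuts of linear steps.

Suppose that $n_\nu=0$, and that $l$ earlier steps $\nu'$ on the same diagonal of the matrix also have $n_{\nu'}=0$. Consider $t_\nu$ and the $l$ minors of size $2$ with corners $t_{\nu'}$ and $t_\nu$. The coefficients of $t_\nu$ in these are $1$ and the $t_{\nu'}$, which are independent at $x$ and hence on $Y_{\nu-1}$. As $Y_\nu=Y_{\nu-1}\times\AAA^1$, it follows that $h_\nu\ge h_{\nu-1}+l+1$. Summing along the fewer than $n$ diagonals and using the Cauchy--Schwarz inequality, we get $h\ge z^2/(2n)$. Thus $z\le(2nH)^{1/2}=o(m)$, and $n_\nu=1$ at all but at most $2z=o(m)$ steps.

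\emph{The basic count.} The \emph{profile} of $x$ consists of the case, the set $\calB$, the set of nonlinear steps, and the numbers $n_\nu$. It determines the $h_\nu$ and $\dim Y_m$. There are at most $3M^h(m+1)^{3h}$ profiles.

Fix a profile, and let $D_\nu$ be the sum of the degrees of the distinct varieties $Y_\nu$ that occur for it. The first cut of a linear step replaces $Y_{\nu-1}$ by the graph of an affine linear function. There are at most $q^{h_\nu}$ such graphs, each of the same degree as $Y_{\nu-1}$. Any other cut uses one of at most $Mq^{h_\nu}$ polynomials of degree at most $a$. Since $\dim Y_m=m-\nu_0-\sum n_\nu$, B\'ezout's theorem gives
\begin{equation}\label{eq:count}
D_m\,q^{h\dim Y_m}\le(aM)^{2h}\,D_{\nu_0}\,q^{(m-\nu_0)h}\,q^{-\sum_{\nu>\nu_0} n_\nu(h-h_\nu)}.
\end{equation}
The logarithms of $(aM)^{2h}$ and of the number of profiles are $O(hm^{1/2}\log m)$, which is $o(m\min\{h,m\})$. So it is enough, in each case, to save at least $(\frac1{2000}-o(1))\,m\min\{h,m\}$ from the exponent $mh$.

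\emph{Case (i).} The steps $\nu\le\beta$ contribute at least $(\beta-o(m))h/2$ to the sum in \eqref{eq:count}, which suffices.

\emph{Case (ii).} Put $f=[K:\FF_q]$, so that $h/2<h_\beta\le f\le h$. We claim that the block $x_B$ has no $f$-spanning strip.

Suppose that it has one. By Lemma~\ref{L:strip}, elements of $W_\beta$ then take arbitrary values and arbitrary partial derivatives in $K$ at $x_B$. In particular $K\subset W(x)$. As $\dim W(x)<2f$, any $u$ with $Ku\subset W(x)$ lies in $K$.

Let $r$ be a row below $B$, let $c$ be a column of $B$, and let $\kappa\in K$. Choose $w\in W_\beta$ whose derivative at $x$ with respect to $t_{1c}$ is $\kappa$, and whose derivatives with respect to the other entries of the first row are $0$. Keep only the minors in $w$ that involve the first row, and replace that row by row $r$. The result is an element of $W$ with value $\kappa x_{rc}$. Hence $x_{rc}\in K$. The entries to the right of $B$ lie in $K$ by the same argument. For any remaining entry $x_{rc}$, bordering the minors in $w\in W_\beta$ by row $r$ and column $c$ gives an element of $W$ with value in $w(x)x_{rc}+K$. So these entries lie in $K$ too.

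Thus $x$ has degree $f$. It has an $f$-spanning strip, so it is free by Lemma~\ref{L:strip}. This contradiction proves the claim.

Applying Lemma~\ref{L:random} to $\lfloor a/24\rfloor$ disjoint strips of $B$, we obtain
\[
D_\beta\le\sum_{f\le h}q^{f\beta(1-1/500)}\le h\,q^{h\beta(1-1/500)}.
\]
This saves $(\frac1{2000}-o(1))mh$ in \eqref{eq:count}.

\emph{Case (iii).} At least $m/4$ entries lie both below and to the right of $B$, and at least $m/5$ of the corresponding steps have $n_\nu=1$. If $h_\nu>h_{\nu-1}$ for at least $m/10$ of these steps, then their values $h_\nu$ are distinct. They contribute at least $(\frac1{200}-o(1))m^2$ to the sum in \eqref{eq:count}, and we are done.

Otherwise, at least $m/10$ of these steps have $h_\nu=h_{\nu-1}$. At such a step, $Y_\nu$ is the graph of a function $y\in W_{\nu-1}$ on $Y_{\nu-1}$. Let $S$ and $R$ be the images of $W_\beta$ and $W_{\nu-1}$ in the function field $\Omega$ of $Y_{\nu-1}$, which is also that of $Y_\nu$. The image of $W_\nu$ in $\Omega$ has dimension $h_\nu=h_{\nu-1}$, so it equals $R$.

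Bordering a minor $s$ of $B$ by the row and column of $t_\nu$ gives a minor $t_\nu s+s'\in W_\nu$, where $s'$ is a polynomial in $t_1,\dots,t_{\nu-1}$. Hence $ys+s'\in R$ for every $s$. For given $Y_{\nu-1}$, this confines $y$ to a single coset of $\{u\in\Omega:uS\subset R\}$.

The space $S$ lies in no subfield of degree at most $h$, since otherwise $K$ would have degree at most $h$. Also $\dim S>h/2$. By Lemma~\ref{L:kneser}, there are at most $q^{3h/4}$ choices for $y$. We may therefore replace $h_\nu$ by $3h/4$ in \eqref{eq:count} at each of these steps, which saves at least $mh/40$.
\end{proof}

\begin{cor}\label{C:medium}
If $\log d_k\le m^{1/10}$, then with probability tending to $1$, every closed point of $V$ of rank at most $H$ is free.
\end{cor}

\begin{proof}
By Lemma~\ref{L:cover} and Corollary~\ref{C:frobenius}(a), summed over the charts, the probability that this fails is at most
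\[
2M\sum_{h=1}^H(2m\Delta)^hq^{\delta h-m\min\{h,m\}/2500}.
\]
This tends to $0$, because $\log M$ and $h\log(2m\Delta q^\delta)$ are both $o(m\min\{h,m\})$.
\end{proof}

We can now combine the estimates for all points of large degree.

\begin{lemma}\label{L:tail}
For fixed $r\geq 1$, the probability that $V$ is singular at a closed point of degree greater than $r$ is at most $8q^{-r}+o(1)$.
\end{lemma}

\begin{proof}
At a free point of degree $e$, the jets of the $f_i$ are uniform and independent. So $V$ is singular there with probability
\[
q^{-ke}\bigl(1-L(q^e,m,k)\bigr)\le q^{-ke}\sum_{j>\delta}q^{-je}\le2q^{-(m+1)e}.
\]
Since $\#X(\FF_{q^e})\le4q^{me}$, the free points of degree greater than $r$ contribute at most $8q^{-r}$.

If $d_1\le m^9$, then \eqref{eq:degrees} gives $\log d_k\le m^{1/10}$. Corollaries~\ref{C:high} and~\ref{C:medium} then account for all the other points.

If $d_1>m^9$, put $T'=\lfloor d_1/2\rfloor$. On each chart, the possible $f_i$ include all polynomials in $t$ of degree at most $d_1$, and these take arbitrary jets on any $T'$ distinct geometric points. The calculation above therefore applies to every closed point of degree at most $T'$. The proof of Corollary~\ref{C:frobenius}(b) applies to all the others, and bounds their contribution by $2mM(4m\Delta)^{2m}q^{-T'}$. This is $o(1)$ by \eqref{eq:degrees}.
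\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(a)]
By Corollary~\ref{C:low}, the probability that $N'_1=\dots=N'_r=0$ tends to $\exp(-\mu_1-\dots-\mu_r)$. Using Lemma~\ref{L:tail} and letting $r\to\infty$, we see that the probability that $V$ is smooth tends to $\exp(-\sum_e\mu_e)$.

As series in $Q^{-1}$, the functions $1/\pi_\infty(Q)$ and $1/\pi_\delta(Q)$ count all partitions and the partitions with parts at most $\delta$, respectively. Hence
\[
\sum_{e\ge1}\mu_e=\sum_{e\ge1}\frac1e\sum_{j\ge1}p_\delta(j+\delta)q^{-je}=-\sum_{j\ge1}p_\delta(j+\delta)\log(1-q^{-j}).
\]
This is finite, since the partition function grows subexponentially.
\end{proof}

\section{Distribution of the number of points}

In the limit, the smooth points of low degree are independent of the singular ones. Conditioning on smoothness therefore leaves their law unchanged.

\begin{proof}[Proof of Theorem~\ref{T:main}(b)]
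Fix nonnegative integers $i_1,\dots,i_l$, and take $r\ge l$. By Lemma~\ref{L:tail}, the probability that $V$ is smooth and $(N_1,\dots,N_l)=(i_1,\dots,i_l)$ changes by at most $8q^{-r}+o(1)$ if we replace smoothness by the condition $N'_1=\dots=N'_r=0$. By Corollary~\ref{C:low}, the probability of the modified event tends to
\[
\exp(-\mu_1-\dots-\mu_r)\prod_{e=1}^l\exp\left(-\frac{\lambda_\delta(q^e)}e\right)\frac{(\lambda_\delta(q^e)/e)^{i_e}}{i_e!}.
\]
Letting $r\to\infty$ and dividing by the positive limit in part (a) gives convergence in distribution.

Each unconditioned moment of $N_1,\dots,N_l$ stays bounded, by Corollary~\ref{C:low}. We condition on an event whose probability is bounded away from $0$, so each conditioned moment also stays bounded. Every monomial in the $N_e$ is therefore uniformly integrable, and the moments converge.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:curves}]
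Take $b=a$, $\delta=1$, and all $d_i=1$. The forms $f_i$ are linearly independent with probability tending to $1$, and every linear subspace of codimension $k$ arises from the same number of independent tuples. Only one partition of $j+1$ has no part greater than $1$, so $p_1(j+1)=p(j+1)-1$. Also $\lambda_1(q)=\lambda(q)$.

A linear section of codimension $m-1$ of the irreducible variety $X_{\Fbar}$ is connected \cite[Theorem~3.3.3]{lazarsfeld}. By adjunction, the genus $g$ of a smooth section satisfies $2g-2=(a^2-2a-1)\deg X$, which tends to infinity.
\end{proof}

The theorem also gives the joint distribution of the point counts over all extensions of $\FF_q$, since $\#V(\FF_{q^j})=\sum_{e\mid j}eN_e$ when $V$ is smooth. The limiting mean of $\#V(\FF_{q^j})$ is $\sum_{e\mid j}\lambda_\delta(q^e)$. Equivalently, the zeta function of $V$ converges in distribution, coefficient by coefficient, to the random Euler product
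\[
\prod_{e\ge1}(1-u^e)^{-P_e},
\]
where the $P_e$ are independent Poisson variables of means $\lambda_\delta(q^e)/e$.

\section{Further remarks}

The Grassmannians interpolate between the deficit found in \cite{bk} and the excess predicted by Conjecture~\ref{C:aekwz}. Fix $a$, and consider complete intersection curves in $\Gr(a,a+b)$. Let the degrees tend to infinity first, as in Theorem~\ref{T:bk}, and then let $b\to\infty$. By \cite[Corollary~1.3]{bk}, the average number of rational points tends to
\[
\lambda(q)\prod_{j>a}(1-q^{-j}).
\]
For $a=1$ this is the value below $q+1$ quoted in the introduction. It exceeds $q+1$ for every $a\ge2$, and it increases to $\lambda(q)$ with $a$.

The constant $\lambda_\delta(q)$ is $q^\delta$ times the Hilbert series, evaluated at $1/q$, of the polynomial ring on Chern classes $c_1,\dots,c_\delta$. For $\delta=1$, this matches the way $\lambda(q)$ arises in \cite{aekwz}, where each marked point contributes the powers of the Chern class of its cotangent line. Theorem~\ref{T:main}(b) suggests that $\lambda_\delta(q)$ is the corresponding constant for varieties of dimension $\delta$.

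Finally, our argument uses the fact that $V$ has small dimension, in order to make it avoid the points whose conjugates impose dependent conditions. We expect the product of Theorem~\ref{T:bk} to give the limiting probability of smoothness for linear sections of large Grassmannians in every codimension. For small $k$, a proof would have to control singularities at these points as well.

\end{document}
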